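# A Structural Dichotomy for Matrix-Vector Multiplication over Every Field

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine which hereditary classes of matrices, over an arbitrary field, can be multiplied by a vector in truly subquadratic time with linear circuits. Call a set of columns *shattered* if the entrywise products of its subsets are linearly independent. The size of the largest shattered set is the *algebraic VC-dimension*. For Boolean matrices it is the usual VC-dimension. We prove that every $n\times n$ matrix of algebraic VC-dimension $d$ can be multiplied by a vector in $O(n^{2-1/d+\epsilon})$ operations, after polynomial preprocessing. Conversely, every hereditary class of unbounded dimension needs $\Omega(n^2/\log n)$ operations. Both bounds are unconditional.

The upper bound extends the theorem of Anand, van den Brand and McCarty from Boolean matrices to all matrices. It has the same exponent and does not depend on the number of distinct entries. It needs only that the products of any $t$ columns span $O(t^d)$ dimensions, and under this hypothesis the exponent is optimal for every integer $d$. As a consequence, if all $k\times k$ submatrices of a matrix have circuits with fewer than $k^2/(11\log k)$ wires, for one fixed $k$, then the whole matrix has a truly subquadratic circuit.

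## 1 Introduction

Iterative algorithms in optimization, learning and scientific computing multiply one matrix by many vectors. It therefore pays to preprocess the matrix. A generic real $n\times n$ matrix still needs order $n^2$ arithmetic operations per vector, so any speedup must come from structure. The question is which structure is needed.

Two largely separate theories give sufficient conditions. The algebraic theory treats matrices given by a formula, such as low-rank and Cauchy matrices, using fast polynomial arithmetic [Ger88, DGP+18]. The combinatorial theory treats Boolean matrices. Anand, van den Brand and McCarty [ABM25] combined differential compression [BL01] with Welzl's spanning trees [Wel88] to obtain time $\tilde O(n^{2-1/d})$ for VC-dimension $d$. They also showed that every proper hereditary class of Boolean matrices has bounded VC-dimension. Here *hereditary* means closed under deleting rows and columns.

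For real matrices, [ABM25] use the Pollard pseudodimension and lose a factor $T$, the number of distinct values in a column. Their bound is thus trivial even for Cauchy matrices. They suggest that the loss should be logarithmic in $T$. We will see that this fails for arithmetic algorithms, so a different parameter is needed.

We measure cost by *linear circuits*, in which each gate computes a fixed linear combination of earlier gates. Let $L(M)$ be the least number of wires in a circuit computing $v\mapsto Mv$. Call a set of $d$ columns *shattered* if the $2^d$ entrywise products of its subsets are linearly independent, where the empty product is the all-ones vector. The *algebraic VC-dimension* $\operatorname{avc}(M)$ is the size of the largest shattered set. This parameter gives a complete characterization.

**Theorem 1.1** (Structural dichotomy; proof in Appendix C). *Let $\mathcal M$ be a hereditary class of matrices over any field.*

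1. *If $\operatorname{avc}(M)\le d$ for all $M\in\mathcal M$, where $d\ge1$, then every $n\times n$ member has $L(M)=O(n^{2-1/d+\epsilon})$, for every $\epsilon>0$.*
2. *If $\operatorname{avc}$ is unbounded on $\mathcal M$, then for every $n\ge2$ some $n\times n$ member has $L(M)\ge n^2/(11\log n)$.*

The order $n^2/\log n$ cannot be raised, since all Boolean matrices have circuits of that size [Lup56].

### 1.1 Our Results

Our upper bound is stated for an algebraic form of the shatter function. Let $c_1,\dots,c_n\in K^m$ be the columns of $M\in K^{m\times n}$. Vectors are multiplied entrywise.

**Definition 1.2** (Growth function). For a sequence $J=(j_1,\dots,j_t)$ of columns, with repetitions allowed, let
$$H(J)=\operatorname{span}\Big\{\prod_{s\in U}c_{j_s}:U\subseteq[t]\Big\}.$$
The *growth function* $\pi_M(t)$ is the maximum of $\dim H(J)$ over sequences of length $t$.

If $M$ is Boolean, then $H(J)$ consists of all functions of a row's pattern on $J$. So $\pi_M$ is the shatter function and $\operatorname{avc}(M)$ is the VC-dimension. Next suppose that $M_{ij}=P_j(x_i)/Q_j(x_i)$, with $x_i\in K^d$ and polynomials of degree at most $\delta$. Clearing denominators gives $\pi_M(t)\le\binom{\delta t+d}{d}$. This covers low-rank and Cauchy matrices. In general, $\operatorname{avc}(M)\le d$ implies $\pi_M(t)\le(2t)^d$ (Lemma 2.1).

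**Theorem 1.3** (Matrix-vector multiplication). *Fix reals $C,d\ge1$ and $\epsilon>0$. If $M\in K^{m\times n}$ satisfies $\pi_M(t)\le Ct^d$ for all $t\ge1$, then*
$$L(M)=O\big(m^{\epsilon}(nm^{1-1/d}+m)\big).$$
*The constant does not depend on the field $K$.*

The circuit can be found from the entries of $M$ with an expected polynomial number of field operations. No formula for the entries is required. For $d=1$ the bound is almost linear, and it covers Cauchy matrices and graphs of linear neighborhood complexity at once.

**Lower bounds.** The next theorem supplies the converse and shows that the exponent is optimal.

**Theorem 1.4** (Proof in Appendix C). *The following hold over every field.*

1. *If $n\ge2$ and $\operatorname{avc}(M)\ge2n$, then some $n\times n$ submatrix $M'$ of $M$ has $L(M')\ge n^2/(11\log n)$.*
2. *For every integer $d\ge1$ there are Boolean $n\times n$ matrices with $\pi_M(t)=O(t^d)$ and $L(M)=\Omega(n^{2-1/d}/\log n)$.*

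Over infinite fields these lower bounds also hold, up to constant factors, for algorithms that multiply, divide and branch (Remark C.2).

### 1.2 Applications

Proofs are in Appendix B.

**From local to global savings.** Cutting a matrix into blocks of constant size turns a saving on the blocks into only a constant-factor saving overall. In fact a polynomial saving is available.

**Corollary 1.5.** *Fix $k\ge2$. If every $k\times k$ submatrix of an $n\times n$ matrix $M$ has a circuit with fewer than $k^2/(11\log k)$ wires, then $L(M)=O(n^{2-1/(2k)})$. In particular, a hereditary class with circuits of size $o(n^2/\log n)$ has truly subquadratic circuits.*

**Entrywise operations.** Circuits for $A$ and $B$ give no evident circuit for their entrywise product or quotient. For hereditary classes, such circuits exist.

**Corollary 1.6.** *Let $\mathcal M_1,\dots,\mathcal M_r$ be hereditary classes with truly subquadratic circuits, and let $P,Q$ be fixed polynomials. Consider the matrices $P(A_1,\dots,A_r)/Q(A_1,\dots,A_r)$, formed entrywise, with $A_s\in\mathcal M_s$ and no zero denominator. These have truly subquadratic circuits.*

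**Kernels and pseudodimension.** Theorem 1.3 applies to all rational kernels in fixed dimension. The most common irrational kernels fall on the other side of the dichotomy, and so does bounded pseudodimension.

**Corollary 1.7.** *For every $n\ge2$, each of the following families contains a real $n\times n$ matrix with $L(M)\ge n^2/(11\log n)$:*

1. *distance matrices $\|x_i-y_j\|_2$ in the plane;*
2. *Gaussian kernel matrices $e^{-(x_i-y_j)^2}$ on the line;*
3. *matrices of pseudodimension at most $1$ with entries in $[2n+1]$.*

Part 3 rules out, for arithmetic algorithms, the logarithmic dependence on $T$ suggested in [ABM25].

### 1.3 Further Related Work

**Boolean matrices.** Cardinal, McCarty and Yuditsky [CMY26] obtain $O(n^{2-1/d}\log n)$ for shatter function $O(t^d)$, using biclique decompositions. Bonnet et al. [BDP+26] study linear neighborhood complexity. Abboud et al. [AASW26] prove lower bounds conditional on the OMv conjecture. Theorem 1.4(2) uses the same norm graphs [ARS99] as [CMY26], with a counting argument like that of [AMY16].

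**Polynomial evaluation.** Van der Hoeven and Lecerf [HL23] evaluate polynomials in a fixed number of variables, at fixed points, in softly linear time. This handles rational kernels that are given explicitly and have no poles. We include a short proof of the weaker form that we need.

**Products of entries.** The matrix of all entrywise products is the Hadamard extension of [GS22]. Monomial proofs of the Sauer–Shelah lemma appear in [Smo97, MR16]. Our lower bounds adapt the dimension method of Shoup and Smolensky [SS97]; see also [KV20]. The main new result is Theorem 1.3, which shows that whenever this method fails on a hereditary class, a fast algorithm exists.

## 2 Preliminaries

**Notation.** Logarithms are to base 2, and $\tilde O$ hides polylogarithmic factors. For $x\in K$, let $x^\dagger=1/x$ if $x\ne0$, and let $0^\dagger=0$. For subspaces $V,V'\subseteq K^m$, let $VV'$ be the span of all products, and let $V|_R$ be the restriction of $V$ to the rows $R$. Note that $H(J)H(J')=H(J,J')$, and that $H(J)\subseteq H(J')$ if $J$ is a subsequence of $J'$.

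**Circuits.** The outputs of a circuit are distinct non-input nodes. Multiplying a polynomial by a fixed polynomial has linear circuits of softly linear size, in any fixed number of variables. So does reducing a univariate polynomial modulo several fixed polynomials, where size is measured against the total degree [GG13].

**Generic choices.** Several steps choose a point at which some nonzero polynomial of degree $m^{O(1)}$ does not vanish. We call such a choice *generic*, and assume that $K$ is large enough to allow it. If it is not, we pass to an extension of degree $O(\log m)$. This preserves $\pi_M$, and simulating the resulting circuit over $K$ costs a factor $O(\log^2m)$.

**Lemma 2.1** (Algebraic Sauer–Shelah lemma). *If $\operatorname{avc}(M)\le d$, then $\pi_M(t)\le\sum_{i\le d}\binom ti\le(2t)^d$.*

*Proof.* Fix $J$ and write $c_U=\prod_{s\in U}c_{j_s}$. Order the sets $U\subseteq[t]$ by $\sum_{s\in U}2^s$. Let $\mathcal F$ consist of those $U$ for which $c_U$ is not spanned by earlier products. Then $|\mathcal F|=\dim H(J)$.

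Suppose that the set system $\mathcal F$ shatters $U$ in the usual sense. We claim that the products $c_V$, for $V\subseteq U$, are independent. Otherwise some $c_V$ is a combination of earlier products $c_{V'}$ with $V'\subseteq U$. Choose $F\in\mathcal F$ with $F\cap U=V$, and multiply this relation by $c_{F\setminus U}$. This expresses $c_F$ by earlier products, a contradiction. Hence $\mathcal F$ has VC-dimension at most $d$, and the Sauer–Shelah lemma applies. ∎

## 3 Matrix-Vector Products from Polynomial Growth

Differential compression predicts a row from a similar row. This cannot work here, since any two rows may differ everywhere. We instead predict each *column* as a quotient of two polynomials in a few sampled columns.

The proof has three parts. Predictions can be multiplied by a vector quickly (Section 3.1). A sample of $b$ columns predicts all but a $\tilde O(1/b)$ fraction of the entries of many rows (Section 3.2). Finally, we group rows by where the prediction fails and predict again on those columns. The growth function bounds the total number of groups (Section 3.3).

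### 3.1 Matrix-Vector Products via Fractions

**Definition 3.1** (Predictor). Let $A$ be a set of columns and $S$ a sequence of columns. A *predictor for $A$ over $S$* is a family of pairs $p_j,q_j\in H(S)$, for $j\in A$. Its *fraction matrix* has entries $p_j(i)q_j(i)^\dagger$. It *misses* the entry $(i,j)$ if $q_j(i)=0$ or $p_j(i)\ne q_j(i)M_{ij}$.

The fraction matrix agrees with $M$ on every entry that is not missed.

**Proposition 3.2** (Proof in Appendix A). *Suppose that $\pi_M(t)\le Ct^d$ for all $t\ge1$. There is $\gamma=\gamma(d)$ such that the following holds for every fixed $0<\eta\le1$. If $S$ has length $b\le m$, then every $m'\times n'$ submatrix of a fraction matrix over $S$ has a circuit of size*
$$O\big(b^\gamma((n')^d+m')^{1+\eta}\big).$$

### 3.2 Existence of Accurate Predictors

Put $\ell=\lceil\log m\rceil+1$. The next lemma holds for every matrix.

**Lemma 3.3.** *Let $Z$ be a nonempty set of rows, $A$ a nonempty set of columns, and $1\le b\le m$. Let $S$ consist of $b$ independent uniform columns from $A$. A randomized procedure finds a predictor for $A$ over $S$ with the following property. In expectation, at least $|Z|/(2\ell)$ rows of $Z$ have at most $12\ell^2|A|/b$ misses.*

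*Proof.* A list $R$ of rows *determines* a row $i$ in a subspace $V$ if every vector of $V$ that vanishes on $R$ also vanishes at $i$. All rows below are drawn independently and uniformly from $Z$.

**Construction.** Write $S=(j_1,\dots,j_b)$. Choose $s$ uniformly from $\{0,\dots,b-1\}$ and let $H=H(j_1,\dots,j_s)$. For each of the $\ell$ *scales* $\lambda\in\{1,2,4,\dots,2^{\ell-1}\}$, draw a list $R_\lambda$ of $\ell\lambda$ rows. For $j\in A$, define
$$H_j=H+c_jH,\qquad Q_{\lambda,j}=\{q\in H:(qc_j)|_{R_\lambda}\in H|_{R_\lambda}\}.$$
The map $q\mapsto qc_j$ sends $H$ onto $H_j|_{R_\lambda}/H|_{R_\lambda}$, with kernel $Q_{\lambda,j}$. So the codimension of $Q_{\lambda,j}$ in $H$ is
$$w_{\lambda,j}=\dim H_j|_{R_\lambda}-\dim H|_{R_\lambda}.$$
Choose $q_j\in Q_{\lambda,j}$ generically, so that it vanishes only at rows where all of $Q_{\lambda,j}$ vanishes. Choose $p_j\in H$ equal to $q_jc_j$ on $R_\lambda$. This gives one predictor for each scale. Return the one with the most rows meeting the stated bound.

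**The scale of a row.** Given $H$, let $\lambda(i)$ be the least scale $\lambda$ such that $\lambda$ random rows determine $i$ in $H$ with probability at least $1/2$. It exists because $2^{\ell-1}\ge|Z|$ random rows include $i$ with probability greater than $1/2$.

We claim that if $Q\subseteq H$ has codimension $w$, then for uniform $i\in Z$,
$$\Pr[\lambda(i)=\lambda\text{ and all of }Q\text{ vanishes at }i]\le4w/\lambda.\tag{1}$$
We use a leave-one-out argument, as in [GW01]. Let $Y$ be the set of rows at which all of $Q$ vanishes. Their evaluation functionals on $H$ span at most $w$ dimensions. Draw $r+1$ rows, where $r=\lfloor\lambda/2\rfloor$. Those that lie in $Y$ and are not determined by the other $r$ have independent functionals, so there are at most $w$ of them. By symmetry, the last row is one of them with probability at most $w/(r+1)\le2w/\lambda$.

On the other hand, $r$ random rows fail to determine a row of scale $\lambda$ with probability greater than $1/2$. For $\lambda\ge2$ this is the minimality of $\lambda(i)$, and for $\lambda=1$ it holds because $\mathbf 1\in H$. This proves (1).

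**The probability of a miss.** Choose $i\in Z$ and $j\in A$ uniformly. The pair $(H,H_j)$ is distributed as $(H(j_1,\dots,j_s),H(j_1,\dots,j_{s+1}))$. Consider three bad events.

1. *$R_{\lambda(i)}$ does not determine $i$ in $H$.* The list consists of $\ell$ independent blocks of $\lambda(i)$ rows. So this has probability at most $2^{-\ell}\le1/b$.
2. *Some $R_\lambda$ determines $i$ in $H$ but not in $H_j$.* Fix $R_\lambda$, $i$ and $S$. Being determined in $H(j_1,\dots,j_s)$ is lost at most once as $s$ increases. So this has probability at most $\ell/b$.
3. *All of $Q_{\lambda(i),j}$ vanishes at $i$.* As $s$ increases, $\dim H(j_1,\dots,j_s)|_{R_\lambda}$ increases by at most $\ell\lambda$ in total. Hence $\mathbb E\,w_{\lambda,j}\le\ell\lambda/b$. By (1), summed over the scales, this event has probability at most $4\ell^2/b$.

Suppose that none of these events occurs, and use the predictor of scale $\lambda(i)$. Then $q_j(i)\ne0$. The vector $q_jc_j-p_j\in H_j$ vanishes on $R_{\lambda(i)}$, and hence at $i$. So $(i,j)$ is not missed.

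The probability of a miss is therefore at most $6\ell^2/b$. By Markov's inequality, in expectation at least half of the rows have at most $12\ell^2|A|/b$ misses under the predictor of their own scale. One of the $\ell$ predictors serves at least a $1/\ell$ fraction of these rows. ∎

### 3.3 A Hierarchy of Predictors

We count groups of rows with an adaptive version of the zero-pattern argument of Rónyai, Babai and Ganapathy [RBG01]. Testing a vector $f\in K^m$ at row $i$ means asking whether $f(i)=0$.

**Lemma 3.4.** *Suppose that some rows each undergo the same number of tests, where the next vector tested depends only on the earlier outcomes. Suppose that, for each of these rows, the product of the vectors that tested nonzero lies in a fixed subspace $V$. Then at most $\dim V$ outcome sequences occur.*

*Proof.* Choose rows $i_1,\dots,i_N$, one for each outcome sequence. List them in lexicographic order, with zero before nonzero. Let $f_r\in V$ be the product belonging to $i_r$, so that $f_r(i_r)\ne0$. If $r<r'$, then at the first differing outcome the same vector is zero at $i_r$ and nonzero at $i_{r'}$. Hence $f_{r'}(i_r)=0$. The matrix $(f_{r'}(i_r))$ is triangular with nonzero diagonal, so $N\le\dim V$. ∎

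Fix a constant integer $k\ge2$, let $m$ be sufficiently large, and put
$$a=\lceil m^{1/(dk)}\rceil,\qquad b=24\ell^2a\le m.$$

**Proposition 3.5.** *Suppose that $M$ has $n=a^k$ columns and $\pi_M(t)\le Ct^d$ for all $t\ge1$. Every set $X$ of rows contains a set $X'$, with $|X'|\ge|X|/(4\ell)^k$, whose submatrix has a circuit of size $\tilde O(a^{\gamma+4d}m^{1+\eta})$.*

*Proof.* We build sets $X=X_0\supseteq X_1\supseteq\dots\supseteq X_k$ and partition each $X_u$ into *classes of level $u$*. Each class is contained in a class of the previous level, its parent. Each class holds a pair $(p_j,q_j)$ for every column $j$. Let $E_u(i)$ be the set of columns that these pairs miss in row $i$. We maintain
$$|E_u(i)|\le n/a^u\quad\text{for all }i\in X_u.\tag{2}$$
A class $Z$ of level $u\ge1$ also has an *active set* $A_Z$ of exactly $n/a^{u-1}$ columns. Outside $A_Z$, its pairs are those of its parent. At level $0$ there is one class, with $p_j=\mathbf 0$ and $q_j=\mathbf 1$. Level $u$ is built in two steps.

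**Splitting.** Choose a sequence $T_u$ of $8\ell a^u$ columns with the following properties.

- (a) For all $i,i'\in X_{u-1}$ with $|E_{u-1}(i)\triangle E_{u-1}(i')|>n/(2a^u)$, some entry of $T_u$ lies in this symmetric difference.
- (b) For each class $W$ of a level $1\le w<u$, at most $16\ell a^{u-w+1}$ entries of $T_u$ lie in $A_W$.

A uniformly random sequence has both properties with high probability. Property (a) fails for a given pair with probability at most $e^{-4\ell}$. Property (b) allows twice the mean, so it follows from the Chernoff bound and a union bound over at most $km$ classes.

For every entry $j$ of $T_u$, test the vectors $q_j$ and $q_jc_j-p_j$ at each row, using the pairs of that row's class. Split every class according to the outcomes. Rows in the same part have the same misses on $T_u$. By (a), their sets $E_{u-1}$ differ in at most $n/(2a^u)$ columns.

In each part $Z$, pick a row $i_0$ and extend $E_{u-1}(i_0)$ to a set $A_Z$ of size $n/a^{u-1}$. Every row of $Z$ then has at most $n/(2a^u)$ misses outside $A_Z$.

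**Predicting.** Draw a single infinite sequence of independent uniform columns, shared by all parts. Let $S_Z$ be its first $b$ entries that lie in $A_Z$. These are independent and uniform in $A_Z$, so we may apply Lemma 3.3 to $Z$, $A_Z$ and $S_Z$. Replace the pairs for $j\in A_Z$ by the resulting predictor. Keep the rows that have at most
$$12\ell^2|A_Z|/b=n/(2a^u)$$
misses in $A_Z$. The kept rows of $Z$ form a class of level $u$, which we also call $Z$. They satisfy (2).

The expected number of kept rows is at least $|X_{u-1}|/(2\ell)$. Hence at least $|X_{u-1}|/(4\ell)$ rows are kept with probability at least $1/(4\ell)$. Let $P_u$ be the first $2ba^{u-1}$ entries of the shared sequence. By the Chernoff bound, every $S_Z$ is a subsequence of $P_u$, except with probability $me^{-b/4}<1/(8\ell)$. Fix an outcome with both properties.

**The number of classes.** Let $N_u$ be the number of classes of level $u$. Distinct classes have distinct outcome sequences for the tests at levels $1,\dots,u$. Each tested vector depends only on earlier outcomes, so Lemma 3.4 applies.

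Fix a row, and consider a test at level $v\le u$ for an entry $j$ of $T_v$. If $v=1$, the tested vector lies in $H(j)$. Otherwise the pair $(p_j,q_j)$ was last replaced by a class $W$ containing the row, of some level $w<v$, with $j\in A_W$. The tested vector then lies in $H(P_w)H(j)$. Charge this test to level $w$. By (b), the number of tests of this row charged to level $w$ is at most
$$2\sum_{v=w+1}^u16\ell a^{v-w+1}\le64\ell a^{u-w+1}.$$

Let $J^*$ consist of two copies of each $T_v$ with $v\le u$, and $64\ell a^{u-w+1}$ copies of each $P_w$ with $w<u$. The sequence $J^*$ does not depend on the row, and every product of some of the row's tested vectors lies in $H(J^*)$. Its length is at most $32\ell a^u+128k\ell ba^u=\tilde O(a^{u+1})$. Therefore
$$N_u\le\pi_M(|J^*|)=\tilde O(a^{(u+1)d}).\tag{3}$$

**The circuit.** Take $X'=X_k$. Let $F_u$ be the matrix on $X'\times[n]$ with entries $p_j(i)q_j(i)^\dagger$, using the pairs of the level-$u$ class of row $i$. Then $F_0=0$, and on these rows
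$$M=(M-F_k)+\sum_{u=1}^k(F_u-F_{u-1}).$$
By (2), the first term has at most one nonzero entry in each row.

The matrix $F_u-F_{u-1}$ is supported on the blocks $Z\times A_Z$, for the classes $Z$ of level $u$. On such a block, $F_u$ is a submatrix of a fraction matrix over $S_Z$. The columns of $F_{u-1}$ split into fewer than $u$ submatrices of fraction matrices, one for each ancestor of positive level. By (3) and $n^d=O(m)$,
$$\sum_Z\big(|A_Z|^d+|Z|\big)\le N_u\Big(\frac n{a^{u-1}}\Big)^d+m=\tilde O(a^{2d}m).$$
Proposition 3.2 now gives total size $\tilde O\big(b^\gamma(a^{2d}m)^{1+\eta}\big)=\tilde O(a^{\gamma+4d}m^{1+\eta})$. ∎

The main upper bound follows.

*Proof of Theorem 1.3.* Assume that $\epsilon\le1$ and that $m$ is large. Take $\eta=\epsilon/4$, and take $k\ge2$ with $(\gamma+4d)/(dk)\le\epsilon/4$. Split the columns into at most $n/m^{1/d}+1$ groups of size $a^k$. Pad the last group by repeating columns, which does not increase the growth function.

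For each group, apply Proposition 3.5 repeatedly to the rows not yet handled. After $O(\ell^{k+1})$ rounds no row remains. Each round costs $\tilde O(m^{1+\epsilon/2})$ wires, so each group costs $O(m^{1+\epsilon})$. Adding the outputs of the groups proves the bound. ∎

**Preprocessing.** Each random step above succeeds with probability at least $1/\operatorname{polylog}m$, and success can be checked. All other steps, including those in Appendix A, are linear algebra or polynomial arithmetic on objects of polynomial size. Generic choices are made at random from polynomially many distinct field elements, which we assume are available. So, given $C$, $d$ and $\epsilon$, the circuit is found with an expected polynomial number of field operations and zero tests.

## 4 Conclusion

A hereditary class of matrices has truly subquadratic linear circuits exactly when its algebraic VC-dimension is bounded. Growth $O(t^d)$ gives the exponent $2-1/d$ over every field, and this is optimal for integer $d$. The combinatorial and the algebraic conditions for fast multiplication of hereditary classes are thus instances of one condition, which is also necessary.

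**Limitations.** We count exact field operations. The lower bounds do not apply to approximation or to word-level table lookups, and we make no claim about numerical stability. On Boolean matrices, [ABM25, CMY26] avoid our factor $m^\epsilon$ and have faster preprocessing. Finally, Theorem 1.4(2) concerns growth $O(t^d)$. Whether $2-1/d$ is optimal for dimension exactly $d\ge3$ is not settled here, even for Boolean matrices.

## A Circuits for Fraction Matrices

We prove Proposition 3.2 by reducing a fraction matrix to rational functions of at most $d$ variables. Throughout, $e\ge1$ is a fixed integer and $0<\eta\le1$ is fixed.

### A.1 Evaluation at Fixed Points

**Lemma A.1** (cf. [HL23]). *For any $m$ fixed points of $K^e$, evaluating a polynomial of degree at most $D$ at these points has a linear circuit of size $O((D^e+m)^{1+\eta})$.*

*Proof.* A *box* is a set of exponents $\{\alpha:0\le\alpha_s<D_s\text{ for all }s\}$ whose sides $D_s$ are powers of two. Fix powers of two $c\ge e$ and $\sigma\ge2$, and put $\rho=c^{e-1}\sigma$. For $N$ a power of $\sigma$, let $f(N)$ be the worst-case circuit size for at most $N$ points and a box of volume $V=\rho^eN$. We show that
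$$f(N)\le e\sigma f(N/\sigma)+\tilde O(N).\tag{4}$$
This gives $f(N)=\tilde O(N^{1+\log_\sigma e})$. The lemma follows by taking $\sigma$ large and $N=\Theta(D^e+m)$.

More than $N$ exponents satisfy $\alpha_s\le D_s/\rho$ for all $s$. So some nonzero polynomial $W$ with these exponents vanishes at all the points. Assume that $D_1$ is the largest side, and put
$$\omega(\alpha)=D_1\sum_s\alpha_s/D_s,\qquad\Delta=\{\alpha\in\mathbb N^e:\omega(\alpha)<eD_1\}.$$
The set $\Delta$ contains the box and the support of $W$. Let $\phi(\alpha)$ be the mixed-radix integer with digits $\omega(\alpha),\alpha_2,\dots,\alpha_e$ and radices $eD_1,\dots,eD_e$. The map $\phi$ is linear. On $\Delta$ it is injective, takes values below $e^eV$, and orders exponents first by $\omega$.

Let $\beta$ maximize $\phi$ on the support of $W$, and scale $W$ so that $z^\beta$ has coefficient 1. Divide the input $P$ by $W$ as follows. Scan $\Delta$ in decreasing order of $\phi$. Whenever $\alpha\ge\beta$ coordinatewise, cancel the term $z^\alpha$ by a multiple of $z^{\alpha-\beta}W$. The other terms of this multiple lie in $\Delta$ and come later in the scan.

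Index coefficients by $\phi$. At the positions $x$ where we cancel, the multipliers satisfy
$$g_x=P_x-\sum_{y>x}g_yW_{x-y+\phi(\beta)},$$
and $g_x=0$ at all other positions. Solve the upper half of this recurrence recursively, apply its contribution with one fixed polynomial multiplication, and then solve the lower half. This computes the multipliers, and then the remainder, with $\tilde O(V)$ wires.

The remainder has the same values as $P$ at the points. Each of its exponents lies in $\Delta$ and has $\alpha_s<\beta_s\le D_s/\rho$ for some $s$. It is therefore a sum of at most $e$ polynomials, each supported in a box with sides $D_s/\rho$ and $cD_{s'}$ for $s'\ne s$. Such a box has volume $V/\sigma$. Splitting the points into $\sigma$ groups proves (4). ∎

### A.2 Rational Kernels with Poles

An *$(e,\delta)$-kernel* is a matrix with entries $P_j(z_i)N_j(z_i)^\dagger$. Here $z_i\in K^e$, and the polynomials $P_j,N_j$ have degree at most $\delta$, where $\delta\ge1$. Denominators may vanish. The next lemma eliminates variables.

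**Lemma A.2.** *Suppose that each row $i$ has a point $z_i\in K^e$ and a vector $h_i\in K^r$ with first coordinate 1. Suppose that each column $j$ has $r\times r$ matrices $A_j,B_j$ of polynomials of degree at most $\delta$, with*
$$A_j(z_i)h_i=q_{ij}h_i,\qquad B_j(z_i)h_i=p_{ij}h_i$$
*for scalars $p_{ij},q_{ij}$. Then the matrix $(p_{ij}q_{ij}^\dagger)$ is a sum of at most $4r^2$ matrices, each an $(e,5r\delta)$-kernel with rescaled rows.*

*Proof.* Fix $j$ and omit it from the notation. For $0\le s\le r$, define $R_s$ and $U_s$ by
$$\det(xI-A(z))=\sum_{s=0}^rR_s(z)x^s,\qquad U_s(z,x)=-\sum_{l>s}R_l(z)x^{l-s-1}.$$
Since $R_r=1$, there is a least $s$ with $R_s(z_i)\ne0$. The scalar $q_i$ is a root of the characteristic polynomial. If $q_i\ne0$, this gives $q_iU_s(z_i,q_i)=R_s(z_i)$. So, whether or not $q_i=0$,
$$q_i^\dagger=q_iU_s(z_i,q_i)^2/R_s(z_i)^2.$$

Let $G_s$ be a generic linear combination of $R_0,\dots,R_{s-1}$, with $G_0=0$. It vanishes at a point $z_i$ only if all of these polynomials do. At $z_i$, the expression $(R_s^2)^\dagger-G_s(G_sR_s^2)^\dagger$ equals $1/R_s^2$ for the least $s$ above, and equals zero for every other $s$. Hence
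$$p_iq_i^\dagger=\sum_{s=0}^rp_iq_iU_s(z_i,q_i)^2\Big((R_s^2)^\dagger-G_s(G_sR_s^2)^\dagger\Big)(z_i).$$

Finally, $p_iq_iU_s(z_i,q_i)^2$ is the first coordinate of $\big(BA\,U_s(z,A)^2\big)(z_i)\,h_i$. It is therefore a sum of $r$ terms, each a coordinate of $h_i$ times a polynomial in $z_i$ of degree at most $4r\delta$. Expanding gives $2r(r+1)\le4r^2$ terms of the required form. ∎

**Lemma A.3.** *There is $\gamma_e$, depending only on $e$, such that every $m\times n$ $(e,\delta)$-kernel has a circuit of size $O(\delta^{\gamma_e}(n^e+m)^{1+\eta})$.*

*Proof.* Discard the columns for which $N_j$ is the zero polynomial, and put $N=\prod_jN_j$. Given the input $v$, add the fractions $v_jP_j/N_j$ along a balanced binary tree. This computes the polynomial
$$P=N\sum_jv_jP_j/N_j,$$
of degree at most $n\delta$, with $\tilde O((n\delta)^e)$ wires. We now use induction on $e$.

**Base case.** Let $e=1$. We may assume that the points are distinct, since outputs can be copied. Let $\mu_i\ge0$ be the multiplicity of $z_i$ as a root of $N$. The constant coefficient of the Laurent expansion of $P/N$ at $z_i$ is a fixed linear function of $P\bmod(z-z_i)^{\mu_i+1}$. These moduli have total degree at most $n\delta+m$. So all the constant coefficients can be computed with $\tilde O(n\delta+m)$ wires.

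This gives the correct contribution of $v_j$ to row $i$ unless $N_j(z_i)=0$. There are at most $n\delta$ such pairs $(i,j)$, and one wire corrects each.

**Inductive step.** Let $e\ge2$. At rows with $N(z_i)\ne0$, evaluate $P$ by Lemma A.1 and divide by the constant $N(z_i)$. Assign each other row to one polynomial $W\in\{N_1,\dots,N_n\}$ that vanishes at its point.

Consider the $m_W>0$ rows assigned to $W$, and let $r=\deg W$, so that $1\le r\le\delta$. After a generic linear change of coordinates and a rescaling, $W$ is monic of degree $r$ in the last variable $y$. Write $z_i=(z_i',y_i)$ and $h_i=(1,y_i,\dots,y_i^{r-1})$.

Let $f$ have degree at most $\delta$. Reducing $f,yf,\dots,y^{r-1}f$ modulo $W$ gives a matrix $A_f$, with entries of degree at most $2\delta$, such that $A_f(z_i')h_i=f(z_i)h_i$. Apply Lemma A.2 with $f=N_j$ and $f=P_j$. These rows become a sum of at most $4\delta^2$ rescaled $(e-1,10\delta^2)$-kernels. By induction they cost $O(\delta^{2+2\gamma_{e-1}}(n^{e-1}+m_W)^{1+\eta})$ wires. Since $\sum_W(n^{e-1}+m_W)\le n^e+m$, the lemma follows. ∎

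### A.3 Finding Coordinates

We use the graded form of a theorem of Eakin and Sathaye.

**Theorem A.4** ([ES76]; see [Cav05, Theorem 2.1]). *Let $R=\bigoplus_{s\ge0}R_s$ be an algebra over an infinite field $R_0$, generated by the finite-dimensional space $R_1$. If $D,g$ are positive integers with $\dim R_D<\binom{D+g}{g}$, then there are $f_1,\dots,f_g\in R_1$ with $R_D=\sum_sf_sR_{D-1}$.*

*Proof of Proposition 3.2.* Let $H=H(S)$ and $e=\lfloor d\rfloor$. The power $H^D$ is the space $H(J)$ for $J$ consisting of $D$ copies of $S$. So $\dim H^D\le C(bD)^d$. Since $e+1>d$, there is $D=O(b^{d/(e+1-d)})$ with
$$\dim H^D<\binom{D+e+1}{e+1}.$$
Apply Theorem A.4 to $\bigoplus_sH^s$, where $H^0=K\mathbf 1$, after extending scalars to the algebraic closure. It gives $f_0,\dots,f_e$ with
$$H^D=f_0H^{D-1}+\dots+f_eH^{D-1}.\tag{5}$$
Equation (5) is guaranteed by the nonvanishing of a minor. This minor is a nonzero polynomial over $K$, of degree at most $m$, in the coordinates of $f_0,\dots,f_e$. A generic choice in $H^{e+1}$ therefore satisfies (5) over $K$. Since $\mathbf 1\in H$, we may also require that $f_0$ has no zero entry.

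Choose a basis of $H^{D-1}$ that begins with $\mathbf 1$. Its size is $r\le C(bD)^d$. Let $h_i\in K^r$ list the values of the basis at row $i$, and put
$$z_i=\big(f_1(i)/f_0(i),\dots,f_e(i)/f_0(i)\big)\in K^e.$$
For each $f\in H$, equation (5) gives constant matrices $A_0,\dots,A_e$ such that $f(i)h_i=\sum_sf_s(i)A_sh_i$ for all $i$. Equivalently,
$$\Big(A_0+\sum_{s=1}^ez_{i,s}A_s\Big)h_i=\frac{f(i)}{f_0(i)}\,h_i.$$

Apply this to $f=p_j$ and $f=q_j$. Dividing both by $f_0$ leaves the fraction matrix unchanged. By Lemma A.2, the fraction matrix is a sum of at most $4r^2$ rescaled $(e,5r)$-kernels. Lemma A.3 completes the proof, since $e\le d$ and $r$ is bounded by a constant times a power of $b$ that depends only on $d$. ∎

## B Applications

*Proof of Corollary 1.5.* Theorem 1.4(1) gives $\operatorname{avc}(M)\le2k-1$. Apply Lemma 2.1 and Theorem 1.3 with $d=2k-1$ and $\epsilon=\frac1{2k-1}-\frac1{2k}$. A hereditary class with circuits of size $o(n^2/\log n)$ meets the hypothesis for a large enough $k$. ∎

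*Proof of Corollary 1.6.* By Theorem 1.1 and Lemma 2.1, each class has polynomially bounded growth. Let $M$ be the quotient matrix, and let $\delta\ge1$ bound the degrees of $P$ and $Q$. Fix a sequence $J$ of $t$ columns. Multiply the space $H(J)$ of $M$ by the product of the $t$ denominator columns. This map is injective. Its image lies in the product, over $s$, of the spaces that $A_s$ assigns to $\delta$ copies of $J$. Hence $\pi_M(t)\le\prod_s\pi_{A_s}(\delta t)$, and Theorem 1.3 applies. ∎

*Proof of Corollary 1.7.* Finitely many linearly independent functions on $\mathbb R$ remain independent on some finite set of points. By Theorem 1.4(1), for parts 1 and 2 it suffices to give $2n$ column functions whose subset products are independent.

For part 1, take $\sqrt{(x-j)^2+1}$ for $j\in[2n]$. This is the distance from $(x,0)$ to $(j,1)$. Analytic continuation around $j+\sqrt{-1}$ negates the $j$th function and fixes the others. The products are thus simultaneous eigenvectors with distinct sign patterns, so they are independent.

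For part 2, take $e^{-(x-2^j)^2}$ for $j\in[2n]$. The products are exponentials of polynomials with distinct linear coefficients. The ratio of any two tends to $0$ or $\infty$ as $x\to\infty$, so they are independent.

For part 3, consider all matrices with $M_{ij}\in\{2i,2i+1\}$. Their rows increase pointwise, so the sets $\{(j,y):M_{ij}\ge y\}$ are nested and the pseudodimension is at most 1. No nonzero multilinear polynomial vanishes on a product of two-element sets. Lemma C.1 below gives the bound. ∎

## C Characterization of Classes with Subquadratic Circuits

**Lemma C.1.** *Let $n\ge2$, let $\mathcal A$ be a set of $n\times n$ matrices, and let $\Gamma\subseteq[n]^2$. Suppose that no nonzero multilinear polynomial in the entries indexed by $\Gamma$ vanishes on all of $\mathcal A$. Then some $M\in\mathcal A$ has $L(M)\ge|\Gamma|/(11\log n)$.*

*Proof.* Let $s\le n^2$ be the maximum of $L$ on $\mathcal A$. A circuit with at most $s$ wires needs at most $2n+2s\le4n^2$ nodes. So there are at most $(16n^4+1)^s$ wiring diagrams.

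Fix a diagram and treat its wire weights as variables. Each matrix entry is a sum over paths, and hence a multilinear polynomial in the weights. Substitution therefore maps multilinear polynomials in the entries to polynomials of degree at most $n^2$ in each weight. The latter form a space of dimension at most $(n^2+1)^s$.

A polynomial that maps to zero for every diagram vanishes on $\mathcal A$. By hypothesis, the combined linear map is injective. Thus
$$2^{|\Gamma|}\le(16n^4+1)^s(n^2+1)^s\le n^{11s}.\qquad∎$$

*Proof of Theorem 1.4.* For part 1, split $2n$ shattered columns into sets $J$ and $J'$ of size $n$. Let $f$ be a nonzero multilinear polynomial in $n$ variables, and let $g\in K^m$ be its value on the columns $J$. The $2^n$ vectors $g\prod_{j\in U}c_j$, for $U\subseteq J'$, are independent. They are all supported on the support of $g$. So $g$ is nonzero in at least $2^n\ge n$ rows.

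Now let $P$ be a nonzero multilinear polynomial in the entries of an $n\times n$ matrix. View it as a polynomial in the last $n-1$ rows, and choose a nonzero coefficient $f$. Substitute for the first row a row of $M$, restricted to $J$, at which $f$ is nonzero. The resulting polynomial is still nonzero. Repeat for the other rows, each time choosing a row of $M$ not used before.

We obtain an $n\times n$ submatrix, with its rows in some order, at which $P$ is nonzero. Apply Lemma C.1 to all such row-permuted submatrices, with $\Gamma=[n]^2$. Permuting rows does not change $L$, so part 1 follows.

For part 2, the identity matrix handles $d=1$. For $d\ge2$, there is a Boolean $n\times n$ matrix with $\Omega(n^{2-1/d})$ ones in which any $d$ columns are all 1 in at most $(d-1)!$ rows [ARS99]. Let $\Gamma$ be its support, and let $\mathcal A$ consist of all Boolean matrices supported in $\Gamma$. On any $t$ columns, a member of $\mathcal A$ has at most
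$$\sum_{i<d}\binom ti+(d-1)!\binom td=O(t^d)$$
row patterns. No nonzero multilinear polynomial vanishes on $\{0,1\}^\Gamma$, so Lemma C.1 applies. ∎

*Proof of Theorem 1.1.* Part 1 follows from Lemma 2.1 and Theorem 1.3. For part 2, choose a member of $\mathcal M$ with algebraic VC-dimension at least $2n$. The submatrix given by Theorem 1.4(1) belongs to $\mathcal M$, since the class is hereditary. ∎

**Remark C.2** (Nonlinear algorithms). Let $K$ be infinite. Suppose that an algorithm computes $Mv$ for all $v\in K^n$ in at most $s$ steps. It may use the four arithmetic operations, arbitrary constants depending on $M$, equality tests and, over $\mathbb R$, sign tests. There are finitely many computation paths, so the inputs following some one path are Zariski dense. Along that path the outputs are rational functions, and they must equal $Mv$ identically. Differentiating the computation at one such input gives a linear circuit for $M$, with two wires per operation and one per output. Hence $s\ge(L(M)-n)/2$ for an $n\times n$ matrix. So the superlinear lower bounds above hold for these algorithms as well, up to a constant factor.
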